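\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\supp}{{\rm supp}}
\newcommand{\ddc}{{\rm dd}^{\rm c}}
\newcommand{\dc}{{\rm d}^{\rm c}}
\renewcommand{\d}{{\rm d}}
\newcommand{\Ac}{\mathscr{A}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Mc}{\mathscr{M}}
\newcommand{\Nc}{\mathscr{N}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Exponential convergence and hyperbolicity\\
for attracting sets in $\P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an arbitrary attracting set $\Ac$ of a holomorphic
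endomorphism of $\P^k$. Under a suitable iterate, every positive closed
current of maximal dimension near $\Ac$ converges exponentially fast to a
combination of finitely many attracting currents. The associated
equilibrium measures are hyperbolic and exponentially mixing. They are the
only ergodic measures of maximal entropy on $\Ac$.
\end{abstract}

\section{Introduction}

Throughout, $f:\P^k\to\P^k$ is a holomorphic map whose algebraic degree $d$
is at least 2, and $\omega$ is the Fubini-Study form of mass 1. The forms
$d^{-n}(f^n)^*\omega$ converge to the Green current $T$. Its local
potentials are continuous, so its powers are well defined, see
\cite{DSsurvey}.

A non-empty open set $U$ with $f(U)\Subset U$ is a {\it trapping region}
and $\Ac:=\cap_{n\geq0}f^n(U)$ is its {\it attracting set}. The
{\it dimension} of $\Ac$ (or of $U$) is the largest integer $s$ such that
$\Ac$ meets $\supp(T^s)$. It is also the largest $s$ such that $\Ac$
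carries a non-zero positive closed current of bidimension $(s,s)$
\cite{Daurat1,Taflin2}. If $s=0$, $\Ac$ is a finite union of attracting
cycles, and if $s=k$ it is equal to $\P^k$. So we assume $1\leq s\leq k-1$
and put $p:=k-s$. Let $\Cc(W)$ be the set of (strongly) positive closed
$(p,p)$-currents of mass 1 on $\P^k$ with support in $W$. The operator
$$\Lambda:=d^{-s}f_*$$
sends $\Cc(U)$ into itself.

Dinh \cite{Dinh} studied $\Lambda$ under the following hypothesis.
\begin{quote}
(D) {\it There are projective subspaces $I$ and $L$, of dimensions $p-1$
and $s$, with $I\cap U=\varnothing$ and $L\subset U$, such that $U$ meets
each fiber of the projection $\P^k\setminus I\to L$ in a set which is
star-shaped at the point of $L$.}
\end{quote}
His main theorem says that for every {\it continuous form} $R\in\Cc(U)$ the
sequence $\Lambda^nR$ converges to a current $\tau$ independent of $R$, the
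attracting current. He deduced that $\nu:=T^s\wedge\tau$ is mixing and has
maximal entropy $s\log d$ on $\Ac$. With de Th\'elin, he asked whether
$\tau$ is the only invariant current, whether $\nu$ is the only measure of
maximal entropy, whether it is exponentially mixing, and whether it has
negative Lyapounov exponents \cite[Section 6]{Dinh}.

The known answers need a contraction hypothesis. Exponential convergence,
uniqueness of $\tau$ and hyperbolicity of $\nu$ were obtained by Taflin
\cite{Taflin1} when the sets in (D) are strictly convex and
$\|\wedge^{s+1}Df\|<1$ on $\overline U$. They were obtained by
Daurat-Taflin \cite{DauratTaflin} under (D) when $p=1$ and $f$ has small
topological degree on $\Ac$. In $\P^2$, Daurat \cite{Daurat2} proved the
uniqueness of the measure of maximal entropy under hypotheses of the same
kind. For a general attracting set, Taflin \cite{Taflin2} constructed
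finitely many attracting currents. For an iterate of $f$, each of them
attracts the continuous forms supported in some smaller trapping region,
and gives a mixing measure of maximal entropy with at least $s$ positive
exponents. The speed of convergence, the uniqueness of invariant currents
and the hyperbolicity are left open in \cite{Taflin2}. We settle these
questions for all attracting sets.

\begin{theorem}\label{th_current}
Let $\Ac$ be an attracting set of dimension $s$ with trapping region $U$.
There are linearly independent currents $\tau_1,\ldots,\tau_m$ in
$\Cc(\Ac)$, permuted by $\Lambda$, and constants $C,c>0$ with the following
property. For every $S\in\Cc(U)$ there is a convex combination $S_\infty$
of the $\tau_i$ such that
$$|\la\Lambda^nS-\Lambda^nS_\infty,\Phi\ra|\leq Ce^{-cn}\|\Phi\|_{\Cc^2}$$
for all $n\geq0$ and all $(s,s)$-forms $\Phi$ of class $\Cc^2$. Moreover,
$$\int_U(f^n)^*\omega^{s+1}\wedge\omega^{p-1}\leq Ce^{-cn}d^{sn}.$$
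\end{theorem}

The last inequality says that the local dynamical degree of order $s+1$ is
always strictly smaller than $d^s$. This property appears as a hypothesis
in \cite[Theorem 1.4]{DauratTaflin} and \cite[Theorem 4.4]{Taflin2}.
Replacing $f$ by an iterate, we can make all the $\tau_i$ invariant.

\begin{theorem}\label{th_measure}
Assume that $\Lambda\tau_i=\tau_i$ for every $i$ and put
$\nu_i:=T^s\wedge\tau_i$. These probability measures have disjoint supports
and the following properties.
\begin{enumerate}
\item Each $\nu_i$ is hyperbolic: it has $s$ strictly positive and $k-s$
strictly negative Lyapounov exponents, the value $-\infty$ being allowed.
\item There are $C,c>0$ such that for all functions $\varphi,\psi$ of class
$\Cc^2$
$$|\la\nu_i,\varphi(\psi\circ f^n)\ra-\la\nu_i,\varphi\ra\la\nu_i,\psi\ra|
\leq Ce^{-cn}\|\varphi\|_{\Cc^2}\|\psi\|_{\Cc^2}.$$
\item The $\nu_i$ are exactly the ergodic measures of maximal entropy
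$s\log d$ on $\Ac$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor_dinh}
Under {\rm (D)}, $\Lambda^nS$ converges to $\tau$ exponentially fast and
uniformly in $S\in\Cc(U)$. In particular, $\tau$ is the only invariant
current in $\Cc(U)$. The measure $\nu$ is hyperbolic, exponentially mixing,
and is the only measure of maximal entropy on $\Ac$.
\end{corollary}

Here is the plan. In Section \ref{section_regularization} we compose
$\Lambda$ with a smoothing operator and use the spectrum of the result to
find finitely many ``irreducible'' trapping regions. Section
\ref{section_deviation} gives a large deviation estimate for the orbits of
tangent $s$-planes. Section \ref{section_hyperbolicity} is the heart of the
proof. In an irreducible region, a Harnack inequality gives the uniqueness
of the invariant current and shows that the $(s+1)$-th exponent is $\leq0$.
This forces the convergence to be faster than any power of $n$, which in
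turn excludes a zero exponent. We deduce Theorem \ref{th_current} in
Section \ref{section_current} and Theorem \ref{th_measure} in Section
\ref{section_measure}. Section \ref{section_remark} contains examples and
the questions which remain.

Several tools are borrowed. Structural discs and the logarithmic estimate
for regularized currents are due to Dinh-Sibony \cite{DSgeometry,DSsuper}.
Test forms with positive $\ddc$ are used as in \cite{Dinh}. Harnack's
inequality was applied to $\ddc$-closed test forms in \cite{Taflin1}, and
the idea of producing trapping regions from supports of currents comes from
\cite{Taflin2}. The control of tangent planes by a cohomological bound is
inspired by \cite{DinhLaminar}.

\section{Regularization of currents}\label{section_regularization}

The letters $C,c$ denote positive constants which may change from line to
line, and $\lesssim$ is an inequality up to such a constant. The mass on
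$W$ is denoted by $\|\cdot\|_W$. We normalize $\ddc$ by
$\omega=\ddc\log\|Z\|^2$. Put $\omega_n:=(f^n)^*\omega$ and
$T_n:=d^{-n}\omega_n=\omega+\ddc g_n$. We have $T_\infty:=T=\omega+\ddc g$,
where $g_\infty:=g$ is continuous and $|g-g_n|\lesssim d^{-n}$. So
\begin{equation}\label{eq_green}
\omega_n=d^nT_N-\ddc(g_{N-n}\circ f^n)\quad\mbox{for } n\leq N\leq\infty.
\end{equation}
The map $S\mapsto T^s\wedge S$ is continuous on $\Cc(\P^k)$ and
$f_*(T^s\wedge S)=T^s\wedge\Lambda S$. If $\pm\ddc h\leq\beta$ for a
positive closed form $\beta$, Stokes' formula gives
\begin{equation}\label{eq_approx}
|\la (T^s-T_l^s)\wedge S,h\ra|\lesssim d^{-l}\|\beta\|
\quad\mbox{for } S\in\Cc(\P^k).
\end{equation}
If $F$ is any endomorphism of algebraic degree $D$ and $S\in\Cc(\P^k)$,
then
\begin{equation}\label{eq_closed}
\|\d(D^{-s}F_*(\varphi S))\|\lesssim D^{-1/2}\|\varphi\|_{\Cc^1}
\end{equation}
with a constant independent of $F$, compare \cite[Proposition 4.7]{Dinh}.
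Indeed, by the Cauchy-Schwarz inequality, $\|F_*(\d\varphi\wedge S)\|^2$ is
at most a constant times
$\|\varphi\|^2_{\Cc^1}\la S,\omega\wedge F^*\omega^{s-1}\ra
\la S,F^*\omega^s\ra$. In particular, for a cut-off function $\chi\geq0$,
the limit values of $\Lambda^n(\chi S)$ are positive closed currents of
mass $\la T^s\wedge S,\chi\ra$.

By invariance, $T^{s+1}$ vanishes on the basin $\cup f^{-n}(U)$.
Regularizing $T^{s+1}$ and applying the $\ddc$-lemma, we get a smooth real
$(s,s)$-form $\Psi$ on $\P^k$ with $\ddc\Psi=\omega^{s+1}$ on any given
compact subset of the basin. We take this subset to contain $f^{-2}(U)$.
A smooth real $(s,s)$-form $\Phi$ on $\P^k$ will be called {\it psh} if
$\ddc\Phi\geq0$ on $\overline U$. Adding a multiple of $\Psi$, we see that
a smooth real form with $\|\Phi\|_{\Cc^2}\leq1$ is the difference of two
psh forms of bounded $\Cc^2$-norm. Define
$$\Phi_n:=d^{-sn}(f^n)^*\Phi\qquad\mbox{and}\qquad a_n:=\|\ddc\Psi_n\|_U.$$
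Then $\|\Phi_n\|_{\Cc^2}\leq C^n\|\Phi\|_{\Cc^2}$ and
$\|\Phi_n\|_{L^1}\lesssim\|\Phi\|_\infty$. If $\Phi$ is psh, so is
$\Phi_n$. On $\overline U$ we have $\ddc\Psi_n=d^nT_n^{s+1}$.

Choose a holomorphic chart $y\mapsto\sigma_y$ of ${\rm Aut}(\P^k)$, defined
near the closed unit ball $\overline\B$, with $\sigma_0={\rm id}$ and
$\sigma_y(f(\overline U))\subset U$ for $y\in\overline\B$. Let $\rho$ be a
probability measure whose density is smooth, radial, and positive exactly
on $\B$. For $0\leq r\leq1$ define
$$\Pi_rS:=\int(\sigma_{ry})_*S\,\d\rho(y)\qquad\mbox{and}\qquad
Q_r:=\Pi_r\Lambda.$$
For $r>0$, $\Pi_r$ sends currents of bounded mass to smooth forms of
bounded $\Cc^1$-norm. If $S$ is positive, $\Pi_rS$ is strictly positive on
the open set $\cup_{|y|<r}\sigma_y(\supp (S))$, and its support is the
closure of this set, see \cite[Section 2.2]{Taflin2}.

Consider a holomorphic map $\Gamma:W\times\P^k\to\P^k$, the projection
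$\pi$ onto the parameter space $W$, and a closed $(p,p)$-current $S$. The
smooth function $G(w):=\la S,\Gamma(w,\cdot)^*\Phi\ra$ is equal to
$\pi_*(S\wedge\Gamma^*\Phi)$. Hence
\begin{equation}\label{eq_slice}
\d G=\pi_*(S\wedge\Gamma^*\d\Phi)\qquad\mbox{and}\qquad
\ddc G=\pi_*(S\wedge\Gamma^*\ddc\Phi).
\end{equation}
So $G$ is psh if $S\geq0$ and $\ddc\Phi\geq0$ on
$\Gamma(W\times\supp (S))$. We apply this, for $\theta$ in the unit disc,
to $\Gamma(\theta,\cdot)=\sigma_{\theta y}$ and to
\begin{equation}\label{eq_disc}
\Gamma(\theta,\cdot)=\sigma_{\theta y_l}\circ f\circ\cdots\circ
\sigma_{\theta y_1}\circ f .
\end{equation}
In the second case, the $\rho^{\otimes l}$-average of
$d^{-sl}\Gamma(\theta,\cdot)_*S$ is $Q^l_{|\theta|}S$. We obtain the
following lemma.

\begin{lemma}\label{lemma_convex}
Let $\Phi$ be psh and $l\geq1$. The functions $\la\Pi_rS,\Phi\ra$, for
$S\in\Cc(f(\overline U))$, and $\la Q_r^lS,\Phi\ra$, for
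$S\in\Cc(\overline U)$, are increasing and convex in $\log r$. They differ
from their values at $r=0$ by at most $Cr\|\Phi\|_{\Cc^1}$ and
$C^lr\|\Phi\|_{\Cc^1}$ respectively.
\end{lemma}

\begin{lemma}\label{lemma_log}
Let $S$ be a positive $(p,p)$-current of mass $\leq1$ with support in
$f(\overline U)$, such that $\d S$ has finite mass. If
$\|\Phi\|_{\Cc^2}\leq1$, $n\geq 1$ and $0\leq r\leq 1$, then
$$|\la\Pi_rS-S,\Phi_n\ra|\lesssim na_n+e^{-n}+C^n\|\d S\|.$$
\end{lemma}
\begin{proof}
We can assume that $\Phi$ is psh. For $\la(\sigma_y)_*S,\Phi_n\ra$, the
second formula in (\ref{eq_slice}) holds up to terms which involve $\d S$
and at most one derivative of $\Phi_n$. So
$G(y):=\la(\sigma_y)_*S,\Phi_n\ra+\epsilon|y|^2$ is psh for
$\epsilon:=C^n\|\d S\|$. The image of the Lebesgue measure of $\B$ under
$y\mapsto\sigma_y(x)$ has a density bounded independently of $x$.
Therefore $\int_\B\Delta G\lesssim a_n+\epsilon$. Put
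$\overline G(r):=\int G(ry)\d\rho(y)$. This function is increasing and
convex in $\log r$, and Green's formula gives
$\overline G'(1)\lesssim\int_\B\Delta G$. For $0<\delta<1$ we get
$$0\leq\overline G(r)-\overline G(0)\lesssim
(a_n+\epsilon)\log(1/\delta)+\delta C^n+\epsilon.$$
It remains to take $\delta=(eC)^{-n}$.
\end{proof}

\begin{proposition}\label{prop_spectrum}
Fix $0<r\leq1$ and write $Q=Q_r$. There are distinct smooth forms
$E_1,\ldots,E_m$ in $\Cc(U)$, permuted by $Q$, with the following
properties, where $n_0$ is the order of the permutation.
\begin{enumerate}
\item For every real $(p,p)$-current $S$ of mass $\leq1$ with support in
$\overline U$, there is a linear combination $Q^\infty S$ of the $E_i$ such
that $\|Q^nS-Q^\infty S\|_\infty\lesssim e^{-cn}$ for positive multiples
$n$ of $n_0$. If $S\in\Cc(\overline U)$, it is a convex combination.
\item If $K_i:=\supp(E_i)$ and $S\in\Cc(K_i)$, then $Q^\infty S=E_i$.
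\end{enumerate}
\end{proposition}
\begin{proof}
The operator $Q$ is compact on the Banach space of continuous real
$(p,p)$-forms vanishing outside $U$. Its powers are bounded, because such a
form lies between two multiples of $\omega^p$ and $Q^n\omega^p$ is positive
of mass 1. By Riesz's theory, $Q^n=Q^nQ^\infty+O(e^{-cn})$, where
$Q^\infty$ is a projection of finite rank commuting with $Q$. On its range,
$Q$ is diagonalizable over $\C$ with eigenvalues of modulus 1. So there are
$n_j\to\infty$ such that $Q^\infty=\lim Q^{n_j}$, and
$Q^{-1}=\lim Q^{n_j-1}$ on the range. Both operators preserve positivity.

A form $R$ in the range is smooth, hence a finite sum of terms $\varphi S$
as in (\ref{eq_closed}). Since $Q^n$ is an average of normalized
push-forwards by endomorphisms of degree $d^n$, the form
$R=\lim Q^{n_j}R$ is closed. Let $\Sc$ be the set of positive forms of mass
1 in the range. It is convex, compact, and non-empty since
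$\Cc(U)\neq\varnothing$. It spans the range since $Q^\infty$ is positive,
and $Q(\Sc)=\Sc$. We use the following observation.
\begin{quote}
$(*)$ If an extremal point $E$ of $\Sc$ is strictly positive on the support
of a smooth form $R\in\Cc(U)$, then $E=Q^\infty R$.
\end{quote}
Indeed, $E\geq cR$ implies $E\geq cQ^\infty R$.

Any $E\in\Sc$ is strictly positive on the support of
$\Pi_{r/2}\Lambda Q^{-1}E$, and so is every element of $\Sc$ close to $E$.
By $(*)$, some neighbourhood of $E$ contains at most one extremal point.
Hence $\Sc$ has finitely many extremal points $E_1,\ldots,E_m$. They are
permuted by $Q$, so $Q^{n_0}$ is the identity on the range. The first
assertion follows, as $QS$ is smooth.

If $S\in\Cc(K_i)$, then $Q^\infty S$ has support in $K_i$. So it is a
convex combination of forms $E_j$ with $K_j\subset K_i$. For such a $j$,
both $QE_i$ and $QE_j$ are strictly positive on the support of
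$\Pi_{r/2}\Lambda E_j$. By $(*)$, $j=i$.
\end{proof}

Write $QE_i=E_{i^+}$ and define
$V_{i^+}:=\cup_{|y|<r}\sigma_y(f(K_i))$. Then $\overline V_i=K_i$, the form
$E_i$ is strictly positive on $V_i$, and $f(K_i)\subset V_{i^+}$. So $V_i$
is a trapping region of dimension $s$ for $f^{n_0}$.

Put $M(\Phi):=\max\{\la S,\Phi\ra,\ S\in\Cc(\overline U)\}$. We say that
$U$ is {\it irreducible} if for every compact set $W\subset U$ there are
$l\geq1$ and $C>0$ such that
\begin{equation}\label{eq_harnack}
M(\Phi)-\la R,\Phi\ra\leq C\|R\|_\infty\big(M(\Phi)-M(\Phi_l)\big)
\end{equation}
for all psh forms $\Phi$ and all continuous forms $R\in\Cc(W)$.

\begin{lemma}\label{lemma_irreducible}
Each $V_i$ is irreducible for $f^{n_0}$.
\end{lemma}
\begin{proof}
Here, $M$ and the word psh refer to $V_i$. By Proposition
\ref{prop_spectrum}, there is a multiple $l$ of $n_0$ such that
$Q^lS\geq c\,\omega^p$ on $W$ for all $S\in\Cc(K_i)$. So $Q^lS-\epsilon R$
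is positive and closed, with support in $K_i$, for some
$\epsilon\gtrsim\|R\|_\infty^{-1}$. Choose $S$ with
$\la S,\Phi_l\ra=M(\Phi_l)$. For $|\theta|\leq r$, the maps (\ref{eq_disc})
send $K_i$ into itself. The submean inequality gives
$$M(\Phi_l)\leq\la Q^lS,\Phi\ra\leq
\epsilon\la R,\Phi\ra+(1-\epsilon)M(\Phi),$$
which is (\ref{eq_harnack}).
\end{proof}

\section{Large deviations}\label{section_deviation}

An {\it admissible pair} $(\phi,\Omega_0)$ consists of a holomorphic map
$\phi:\P^s\to\P^k$ of algebraic degree $D\geq1$ and a K\"ahler form
$\Omega_0$ on $\P^s$ of degree $\leq2D$, such that $\Omega_0-\phi^*\omega$
is a finite, possibly empty, sum of pull-backs of $\omega$ by holomorphic
maps $\P^s\to\P^k$. Define
$$\phi_n:=f^n\circ\phi,\quad \alpha_n:=\phi_n^*\omega,\quad
\Omega_n:=\Omega_{n-1}+\alpha_n,\quad \delta_n:=Dd^n,\quad
\vartheta_n:=\delta_n^{-1}\alpha_n.$$
The pairs $(\phi_n,\Omega_n)$ are again admissible. The probability
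measures $P_N:=\vartheta_N^s$ converge to $P_\infty:=D^{-s}(\phi^*T)^s$.
{\it All the constants in this section are independent of the pair.}

The basic example is the inclusion of a projective subspace $L$ of
dimension $s$, with $\Omega_0=\omega_{|L}$. We call it the {\it standard
pair} of $L$. In this case $P_N=T_N^s\wedge[L]$. Recall that
$\omega^p=\int[L]\,\d L$, where $\d L$ is the unitary invariant probability
measure.

The tangent planes of $\phi_n$ are recorded in the following way. Let $X$
be the compact set of couples $z=(x,H)$, where $H$ is a Hermitian
endomorphism of $T_x\P^k$ with $0\leq H\leq1$. With
$B:=Df(x)\,H\,Df(x)^*$, define
$$\widehat f(z):=\big(f(x),B(1+B)^{-1}\big),\qquad J(z):=\log\det(1+B),
\qquad q(z):={\rm tr}\wedge^sH.$$
These maps are smooth, even over the critical set of $f$. Let
$z_n:=(\phi_n,D\phi_nD\phi_n^*)$, the adjoint being taken with respect to
$\Omega_n$ and $\omega$, and let $q_n:=q(z_n)$. If $A$ is the matrix of
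$D\phi_{n+1}$ in orthonormal bases for $\Omega_n$ and $\omega$, then
$\Omega_{n+1}$ has matrix $1+A^*A$ and $B=AA^*$. Hence
\begin{equation}\label{eq_riccati}
z_{n+1}=\widehat f(z_n),\qquad
J(z_n)=\log\frac{\Omega_{n+1}^s}{\Omega_n^s},\qquad
q_n=\frac{\alpha_n^s}{\Omega_n^s}.
\end{equation}
Since $\alpha_n\leq\Omega_n$ and $\alpha_{n+1}\lesssim\alpha_n$, we also
have
\begin{equation}\label{eq_growth}
\alpha_n\geq q_n\Omega_n,\qquad \Omega_n\geq e^{q_n}\Omega_{n-1},\qquad
q_{n+1}\leq Cq_n.
\end{equation}

\begin{lemma}\label{lemma_deviation}
There is a constant $C_0$ with the following property. Let $h$ and $b(h)$
be of one of the two types:
\begin{enumerate}
\item $h=-\log(q+\eta)$ with $0<\eta\leq1$, and $b(h):=C_0$;
\item $h$ is a smooth function of $x\in\P^k$, and
$b(h):=\max_{S\in\Cc(\P^k)}\la T^s\wedge S,h\ra$.
\end{enumerate}
Then for every $b>b(h)$ there are $C,c>0$ such that
$$P_N\big\{h(z_0)+\cdots+h(z_{n-1})\geq nb\big\}\leq Ce^{-cn}
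\quad\mbox{for } n\leq N\leq\infty.$$
\end{lemma}
\begin{proof}
In this proof, constants $C_h$ may depend on $h$ and constants $C$ may not.
Assume first that $N$ is finite and write $\vartheta:=\vartheta_N$. For
$t>0$ small, depending on $h$ and $b$, put
$$h_j:=h(z_j),\qquad w_j:=e^{t(h_0+\cdots+h_{j-1})},\qquad
Z_j:=\int w_j\vartheta^s.$$

{\it Step 1: derivatives of the weights.} The form $\Omega_j$ is induced by
an immersion of $\P^s$ in a product of copies of $\P^k$, one component of
which is $\phi_j$. Let $\xi$ be the image of a local holomorphic frame of
$\wedge^sT\P^s$. Write $\xi=\xi'+\xi''$, where $\xi'$ is the image of the
frame under $\phi_j$. This decomposition is holomorphic and orthogonal, and
$q_j=|\xi'|^2/|\xi|^2$. The curvature of $T\P^k$ is at most $2\omega$ in
the sense of Griffiths. So $\ddc\log|\cdot|^2\geq-2s\Omega_j$ for each of
$\xi,\xi',\xi''$. Therefore
$$\kappa_j:=\ddc\log|\xi|^2+(2s+1)\Omega_j$$
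is a global smooth closed form with $\kappa_j\geq\Omega_j$, and both
$\ddc\log q_j$ and $\ddc\log(1-q_j)$ are $\geq-\kappa_j$. This means that
$$\ddc q_j\geq\frac{\d q_j\wedge\dc q_j}{q_j}-q_j\kappa_j,\qquad
-\ddc q_j\geq\frac{\d q_j\wedge\dc q_j}{1-q_j}-(1-q_j)\kappa_j$$
on $\{0<q_j<1\}$, which is dense unless $q_j\equiv1$. It follows that
$\pm\ddc q_j\leq\kappa_j$ and $\d q_j\wedge\dc q_j\leq\kappa_j$. For both
types of $h$ we obtain
$$|h_j|\leq C_h,\qquad\pm\ddc h_j\leq C_h\kappa_j,\qquad
\d h_j\wedge\dc h_j\leq C_h\kappa_j.$$
Define $\Xi_j:=\kappa_j+\frac13\sum_{i<j}(3/2)^{j-i}\kappa_i$. Then
$\kappa_i\leq3(2/3)^{j-i}\Xi_j$ for $i\leq j$. Summing geometric series, we
get
\begin{equation}\label{eq_weight}
\pm\ddc w_j\leq C_htw_j\Xi_j\qquad\mbox{and}\qquad
\d w_j\wedge\dc w_j\leq C_ht^2w_j^2\Xi_j.
\end{equation}

{\it Step 2: weighted masses.} Let $\beta,\beta'$ be smooth positive closed
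$(1,1)$-forms with $\beta\geq\Xi_j$ and $\beta-\beta'=\ddc v$,
$|v|\leq C$. We claim that for $1\leq a\leq s$ and $t$ small
\begin{equation}\label{eq_absorb}
\int w_j\beta^a\wedge\vartheta^{s-a}\leq
(1+C_ht)\int w_j\beta'^a\wedge\vartheta^{s-a}.
\end{equation}
Put $I:=\int w_j(\beta+\beta')^a\wedge\vartheta^{s-a}$. By Stokes' formula
and (\ref{eq_weight}), the two integrals in (\ref{eq_absorb}) differ by at
most $C_htI$. For the same reason, $I$ differs from
$\int w_j(2\beta')^a\wedge\vartheta^{s-a}$ by at most $C_htI$. This proves
the claim.

For $1\leq j\leq N$, (\ref{eq_green}) and (\ref{eq_riccati}) give
$$\Xi_j-\tfrac32\Xi_{j-1}=\kappa_j-\kappa_{j-1}=(2s+1)\delta_j\vartheta+
\ddc\big(J(z_{j-1})-(2s+1)g_{N-j}\circ\phi_j\big).$$
So we can take $\beta=\Xi_j$ and
$\beta'=\frac32\Xi_{j-1}+(2s+1)\delta_j\vartheta$. Since
$|\log(w_j/w_{j-1})|\leq C_ht$, the numbers
$I_{j,a}:=Z_j^{-1}\delta_j^{-a}\int w_j\Xi_j^a\wedge\vartheta^{s-a}$
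satisfy
$$I_{j,a}\leq(1+C_ht)\Big[\Big(\frac3{2d}\Big)^aI_{j-1,a}
+C\sum_{a'<a}I_{j-1,a'}\Big].$$
We have $I_{j,0}=1$ and $3/(2d)\leq3/4$. Also $I_{0,a}\leq C$, because
$\kappa_0$ has degree at most $(4s+2)D$. By induction on $a$,
$I_{j,a}\leq C$ for all $j\leq N$ when $t$ is small. Apply
(\ref{eq_absorb}) again, with
$\beta=\Xi_j+\delta_j(\vartheta+\vartheta_{j+l})$ and
$\beta'=\Xi_j+2\delta_j\vartheta$. We get
\begin{equation}\label{eq_mass}
\int w_j\big(\delta_j^{-1}\Xi_j+\vartheta+\vartheta_{j+l}\big)^s\leq CZ_j
\quad\mbox{for } 0\leq l\leq N-j.
\end{equation}

{\it Step 3: weighted means.} Let $\epsilon>0$. We show that for some $l$
and all small $t$
\begin{equation}\label{eq_mean}
\int w_jh_j\vartheta^s\leq(b(h)+\epsilon)Z_j\quad\mbox{for } j\leq N-l.
\end{equation}
Put $\Theta:=\sum_{a=0}^{s-1}\vartheta^a\wedge\vartheta_{j+l}^{s-1-a}$. For
$u=h_j$ or $u=1$ we have
\begin{equation}\label{eq_parts}
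\int w_ju(\vartheta^s-\vartheta_{j+l}^s)=\delta_{j+l}^{-1}
\int(g_{N-j-l}\circ\phi_{j+l})\,\ddc(w_ju)\wedge\Theta.
\end{equation}
By Step 1, $\ddc(w_ju)-w_j\ddc u$ lies between $\pm C_htw_j\Xi_j$.

If $h$ is of the first type, take $l=0$. The form $\kappa_j-\ddc h_j$ is
positive because $\ddc\log q_j\geq-\kappa_j$. By Stokes' formula,
(\ref{eq_weight}) and (\ref{eq_mass}),
$$\int w_j(\kappa_j-\ddc h_j)\wedge\Theta\leq(C+C_ht)\delta_jZ_j.$$
Since $\ddc h_j$ is the difference of the positive forms $\kappa_j$ and
$\kappa_j-\ddc h_j$, the expression (\ref{eq_parts}) for $u=h_j$ is at most
$(C+C_ht)Z_j$. Moreover, $h_jq_j\leq1$, so
$\int w_jh_j\vartheta_j^s\leq\delta_j^{-s}\int w_j\Omega_j^s\leq CZ_j$.
This gives (\ref{eq_mean}) with a constant $C_0$ independent of $\eta$.

If $h$ is of the second type, (\ref{eq_parts}) has modulus at most
$C_hd^{-l}Z_j$. Consider the positive currents
$S_j:=Z_j^{-1}\delta_j^{-s}(\phi_j)_*(w_j[\P^s])$. We have just seen that
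$$Z_j^{-1}\int w_jh_j\vartheta^s\leq\la S_j,hT_l^s\ra+C_hd^{-l}
\qquad\mbox{and}\qquad|\la S_j,T_l^s\ra-1|\leq C_hd^{-l}.$$
By (\ref{eq_weight}) and (\ref{eq_mass}), $\|S_j\|\leq C$ and
$\|\d S_j\|\leq C_ht$. Fix $l$ and let $t\to0$, the pair and the indices
$j,N$ being arbitrary. Any limit value $S$ of the $S_j$ is positive and
closed, with mass within $C_hd^{-l}$ of 1. By (\ref{eq_approx}), it
satisfies $\la S,hT_l^s\ra\leq b(h)+C_hd^{-l}$. So (\ref{eq_mean}) holds if
we take first $l$ large and then $t$ small.

Finally, (\ref{eq_mean}) implies
$Z_{j+1}\leq(1+t(b(h)+\epsilon)+C_ht^2)Z_j$ for $j\leq N-l$. For a fixed
small $t$, we deduce that $Z_n\lesssim e^{tn(b(h)+2\epsilon)}$ for
$n\leq N$. This bound passes to the limit $N\to\infty$. Markov's inequality
completes the proof.
\end{proof}

Let $\Mc$ be the set of measures $T^s\wedge S$ with $S\in\Cc(\overline U)$
and $\Lambda S=S$. Such an $S$ has support in $\Ac$, so $\Mc$ depends only
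on $\Ac$. Let $X_U$ be the set of $(x,H)\in X$ with $x\in\overline U$ and
${\rm rank}(H)\leq s$. Let $\widehat\Mc$ be the compact set of
$\widehat f$-invariant probability measures $\widehat\mu$ on $X_U$ which
project to an element of $\Mc$ and satisfy
$\la\widehat\mu,-\log q\ra\leq C_0$. We say that sets $O_n\subset\P^s$,
depending on the pair, are {\it negligible} if
$$P_N\big(O_n\cap\phi^{-1}(\overline U)\big)\leq Ce^{-cn}
\quad\mbox{for } n\leq N\leq\infty.$$

\begin{proposition}\label{prop_deviation}
The set $\widehat\Mc$ is non-empty. If $u$ is a continuous function on $X$
and $b>\max_{\widehat\Mc}\la\widehat\mu,u\ra$, then the sets
$\{u(z_0)+\cdots+u(z_{n-1})\geq nb\}$ are negligible.
\end{proposition}
\begin{proof}
Let $\widehat\mu$ be an invariant probability measure on $X_U$ such that
$\la\widehat\mu,h\ra\leq b(h)$ for all $h$ in Lemma \ref{lemma_deviation}.
We check that $\widehat\mu\in\widehat\Mc$. Letting $\eta\to0$ gives the
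condition on $q$. By the Hahn-Banach theorem, the projection $\mu$ of
$\widehat\mu$ is equal to $T^s\wedge S$ for some $S\in\Cc(\P^k)$. Being
invariant, $\mu$ has support in $\Ac$. Let $0\leq\chi\leq1$ be a cut-off
function with support in $U$, equal to 1 on $\Ac$. The mass of
$\Lambda^n((1-\chi)S)$ tends to 0. So a limit value $S'$ of the Ces\`aro
means of $\Lambda^nS$ is an invariant element of $\Cc(\overline U)$, and
$T^s\wedge S'=\mu$.

The probability measures on $X_U$ with $\la\cdot,u\ra\geq b$ form a compact
set disjoint from $\widehat\Mc$. By the above, it is covered by finitely
many open sets of the form $\{\la\cdot,h\ra>b(h)+\epsilon\}$ or
$\{\la\cdot,v\circ\widehat f-v\ra>\epsilon\}$, with $v$ continuous and
$\epsilon>0$. Consider the uniform measure on $z_0,\ldots,z_{n-1}$. It
belongs to no set of the second kind when $n$ is large, and Lemma
\ref{lemma_deviation} deals with the sets of the first kind.

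If $\widehat\Mc$ were empty, the same argument would give
$P_\infty(\phi^{-1}(U))=0$ for all pairs. Integrating over the standard
pairs, we would get $T^s=0$ on $U$.
\end{proof}

Let $\lambda_1\geq\cdots\geq\lambda_k\geq-\infty$ denote the Lyapounov
exponents of $f$ and put $\gamma_j:=\lambda_1+\cdots+\lambda_j$. We use the
one-sided Oseledec theorem, which requires neither invertibility nor a
lower bound on $Df$ \cite{Ruelle}. Put
$\psi_n^j:=\log\|\wedge^jDf^n\|$. If $\mu$ is ergodic, then
$\gamma_j=\inf_n\frac1n\la\mu,\psi_n^j\ra$, and this infimum is a limit. By
subadditivity, if $\psi$ is continuous and $\psi\geq\psi_l^j/l$ for some
$l$, then
\begin{equation}\label{eq_subadditive}
\psi_n^j\leq\psi+\psi\circ f+\cdots+\psi\circ f^{n-1}+O(1).
\end{equation}

\begin{lemma}\label{lemma_exponent}
Let $\widehat\mu\in\widehat\Mc$ and let $\mu$ be its projection. Then
$\lambda_s>0$ $\mu$-almost everywhere. If moreover $\lambda_{s+1}\leq0$
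almost everywhere, then $\la\widehat\mu,J\ra=2\la\mu,\gamma_s\ra$.
\end{lemma}
\begin{proof}
Let $z=(x,H)$ be a typical point and $q_n:=q(\widehat f^n(z))$. Since
$\log q$ is integrable, $\frac1n\log q_n\to0$ and the Ces\`aro means of
$q_n$ have a positive limit. The image $Y$ of $H$ has dimension $s$. Endow
it with the metric $\Omega_0$ given by $H^{-1}$, and put
$\alpha_n:=(\omega_n)_{|Y}$. Then (\ref{eq_riccati}) and (\ref{eq_growth})
hold. So $\alpha_n\geq q_ne^{q_1+\cdots+q_n}\alpha_0$, and every non-zero
vector of $Y$ has a positive exponent.

If $\lambda_{s+1}\leq0$, then $Y$ is a complement of the space of vectors
with exponent $\leq0$. Hence
$\frac1n\log(\alpha_n^s/\alpha_0^s)\to2\gamma_s$. We conclude with the
identity
$\sum_{j<n}J(\widehat f^j(z))=\log(\alpha_n^s/\alpha_0^s)+\log(q_0/q_n)$.
\end{proof}

For an admissible pair, let $Y_n$ be the image of $D\phi_n$. At points
where $\alpha_n^s\neq0$, let $\Nc_n$ be the norm of the map
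$T\P^k/Y_0\to T\P^k/Y_n$ induced by $Df^n$.

\begin{corollary}\label{cor_normal}
Let $\lambda$ be a real number. Assume that $\Mc$ is the convex hull of
finitely many ergodic measures, each with $\lambda_s>0\geq\lambda_{s+1}$
and $\lambda_{s+1}<\lambda$. Then outside negligible sets
\begin{equation}\label{eq_wedge}
\|\wedge^{s+1}Df^n\|^2\circ\phi\leq e^{2\lambda n}\,\Omega_n^s/\Omega_0^s.
\end{equation}
Moreover, for every Borel set $W\subset\phi^{-1}(\overline U)$
\begin{equation}\label{eq_normal}
\int_W\Nc_n\d P_n\lesssim e^{\lambda n}+
e^{-cn}\Big(\int_W\Nc_n^2\d P_n\Big)^{1/2}.
\end{equation}
\end{corollary}
\begin{proof}
Choose $l$ and a continuous function $\psi\geq\psi_l^{s+1}/l$ whose mean is
smaller than $\gamma_s+\lambda$ for each of these ergodic measures. By
Lemma \ref{lemma_exponent}, $\la\widehat\mu,2\psi-J\ra<2\lambda$ on
$\widehat\Mc$. Proposition \ref{prop_deviation}, (\ref{eq_riccati}) and
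(\ref{eq_subadditive}) give (\ref{eq_wedge}). Where (\ref{eq_wedge}) holds,
$$\Nc_n^2\alpha_n^s\leq(\|\wedge^{s+1}Df^n\|^2\circ\phi)\,\alpha_0^s
\leq e^{2\lambda n}\Omega_n^s,$$
and $\int\Omega_n^s\leq(2\delta_n)^s$. We apply the Cauchy-Schwarz
inequality on this part of $W$ and on its complement.
\end{proof}

\section{Hyperbolicity}\label{section_hyperbolicity}

We write $O(n^{-\infty})$ for a quantity which is $O(n^{-a})$ for every
$a>0$. This section is devoted to the following result.

\begin{theorem}\label{th_irreducible}
Assume that $U$ is irreducible. Then $\Cc(\overline U)$ contains a unique
invariant current $\tau$, and
$\la\Lambda^nS-\tau,\Phi\ra=O(n^{-\infty})$ uniformly for
$S\in\Cc(\overline U)$ and $\|\Phi\|_{\Cc^2}\leq1$. The measure
$\nu:=T^s\wedge\tau$ is ergodic and $\lambda_s>0>\lambda_{s+1}$.
\end{theorem}

The proof consists of four lemmas. Let $\Phi$ be a psh form with
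$\|\Phi\|_{\Cc^2}\leq1$. Let $l$ be given by (\ref{eq_harnack}) for
$W:=\cup_{|y|\leq1}\sigma_y(f(\overline U))$. The sequence
$M_n:=M(\Phi_n)$ is bounded and decreasing. So the numbers
$\Delta_n:=M_n-M_{n+l}\geq0$ have a finite sum.

\begin{lemma}\label{lemma_unique}
There is a current $\tau$ such that $\Lambda^nS\to\tau$ uniformly in
$S\in\Cc(\overline U)$. The measure $\nu$ is ergodic and $\lambda_s>0$.
\end{lemma}
\begin{proof}
Let $S\in\Cc(f(\overline U))$. The function $M_n-\la\Pi_rS,\Phi_n\ra$ is
non-negative and concave in $\log r$ for $r\leq1$. By (\ref{eq_harnack}),
it is $\lesssim\Delta_n$ at $r=1/2$. So there is a constant $C_1$ such that
\begin{equation}\label{eq_concave}
M_n-\la\Pi_rS,\Phi_n\ra\leq C_1\Delta_n\log(1/r)\quad\mbox{for }
0<r\leq1/2.
\end{equation}
Taking $r=(eC)^{-n}$ and using Lemma \ref{lemma_convex}, we get
\begin{equation}\label{eq_oscillation}
0\leq M_n-\la S,\Phi_n\ra\lesssim n\Delta_n+e^{-n}.
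\end{equation}
Since $\sum\Delta_n<\infty$, we have $\liminf n\Delta_n=0$. The minimum of
$\la\cdot,\Phi_n\ra$ on $\Cc(\overline U)$ increases with $n$, so it has
the same limit as $M_n$. This proves the convergence. In particular,
$\Mc=\{\nu\}$.

Let $h$ be a continuous function on $\P^k$ and $\epsilon>0$. Let $O_n$ be
the open set where
$|\frac1n\sum_{j<n}h\circ f^j-\la\nu,h\ra|>\epsilon$. Apply Proposition
\ref{prop_deviation} to $\pm h$ and to the pair $(\phi_i,\Omega_i)$ obtained
from the standard pair of $L$. Integrating in $L$ gives
\begin{equation}\label{eq_birkhoff}
(T^s\wedge\omega^p)\big(\overline U\cap f^{-i}(O_n)\big)\lesssim e^{-cn}
\quad\mbox{uniformly in } i\geq0.
\end{equation}
For a smooth $R\in\Cc(U)$ we have $R\lesssim\omega^p$ and
$(f^i)_*(T^s\wedge R)\to\nu$. Hence $\nu(O_n)\lesssim e^{-cn}$, and $\nu$
is ergodic. Lemma \ref{lemma_exponent} gives $\lambda_s>0$.
\end{proof}

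From now on, $R:=\Pi_{1/2}\tau$, $R':=\Pi_1\tau$ and $\mu:=T^s\wedge R$.
The form $R'$ is strictly positive on $\supp(R)$. Up to bounded terms the
$\psi_n^j$ are quasi-psh, so they are $\mu$-integrable by the
Chern-Levine-Nirenberg inequality. The exponents below are those of $\nu$.

\begin{lemma}\label{lemma_weak}
We have $\lambda_{s+1}\leq0$. If $\lambda_{s+1}\neq-\infty$, then
$\la\mu,\psi_n^s\ra-n\gamma_{s+1}\to+\infty$.
\end{lemma}
\begin{proof}
Assume that $\lambda_{s+1}\neq-\infty$. Put
$u:=\log(\epsilon+\|\wedge^{s+1}Df^n\|_2^2)$, with the Hilbert-Schmidt norm
and $\epsilon>0$. Since $T^*\P^k$ has negative curvature,
$\ddc u\geq-C\omega_n$ with $C=2(s+1)$. By (\ref{eq_green}),
$\ddc(u-Cg_{N-n}\circ f^n)\geq-Cd^nT_N$. So the form
$$(u-Cg_{N-n}\circ f^n)T_N^s+Cd^{n-N}\Psi_N$$
is psh. By Lemma \ref{lemma_convex}, its value on $\tau$ is at most its
value on $R$. The values of $\Psi_N$ on $\Cc(\overline U)$ are bounded.
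Letting $N\to\infty$ and then $\epsilon\to0$, we obtain
\begin{equation}\label{eq_submean}
\la\mu,\psi_n^{s+1}\ra\geq\la\nu,\psi_n^{s+1}\ra-O(1)\geq
n\gamma_{s+1}-O(1).
\end{equation}

Let $\chi\geq0$ be a cut-off function equal to 1 on $\supp(R)$, such that
$R'$ is strictly positive on $\supp(\chi)$. Then
$\ddc\chi\wedge\omega^{p-1}$ is a multiple of the difference of two
elements of $\Cc(U)$. As $T^{s+1}=0$ on $U$, (\ref{eq_green}) and Lemma
\ref{lemma_unique} give
$$\int\chi T^s\wedge\omega_n\wedge\omega^{p-1}=
-\la T^s\wedge\Lambda^n(\ddc\chi\wedge\omega^{p-1}),g\ra\to0.$$
The norm of $Df^n$ on any $p$-plane is at least its $(s+1)$-th singular
value, which is $\exp(\psi_n^{s+1}-\psi_n^s)$. Since $T^s$ is strongly
positive, the square of this singular value tends to 0 in $L^1(\mu)$. By
Jensen's inequality, $\la\mu,\psi_n^s-\psi_n^{s+1}\ra\to+\infty$. Together
with (\ref{eq_submean}), this proves the second assertion.

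Since $(f^j)_*\mu\to\nu$, (\ref{eq_subadditive}) implies
$\limsup\frac1n\la\mu,\psi_n^s\ra\leq\gamma_s$. Therefore
$\gamma_{s+1}\leq\gamma_s$.
\end{proof}

\begin{lemma}\label{lemma_fast}
We have $\la\Lambda^nS-\tau,\Phi\ra=O(n^{-\infty})$, uniformly in
$S\in\Cc(\overline U)$ and $\Phi$.
\end{lemma}
\begin{proof}
Fix a small $\lambda>0$. We show that (\ref{eq_concave}) can be used with
$r=e^{-2\lambda n}$. For $i\geq1$ put
$\Gamma(y,\cdot):=f^n\circ\sigma_y\circ f^i$ and
$$G_1(y):=\la(\sigma_y)_*\Lambda^iR,\Phi_n\ra,\qquad
G_2(y):=\la(\sigma_y)_*\Lambda^iR',\Psi_n\ra.$$
For a subspace $L$, consider the admissible pair given by
$\phi:=\sigma_y\circ f^i_{|L}$ and $\Omega_0:=\phi^*\omega+\omega_{|L}$.
Define
$$A_a(y):=\int\d L\int_{L\cap\supp(R)}\Nc_n^a\,\d P_n,\qquad a=1,2.$$
We claim that, uniformly in $i$ and $n$,
\begin{equation}\label{eq_gradient}
|\nabla G_1|\lesssim A_1\qquad\mbox{and}\qquad A_2\lesssim\Delta G_2.
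\end{equation}
The vectors $v_j:=\partial\Gamma/\partial y_j$ are the images under $Df^n$
of the vectors $\partial\sigma_y/\partial y_j$, which are bounded and span
the tangent space uniformly. So $\sum_j|v_j \bmod Y_n|^2$ is comparable to
$\Nc_n^2$.

By (\ref{eq_slice}), $\partial G_1/\partial y_j$ is the value of $R$ on the
contraction of $\delta_n^{-s}\Gamma^*\d\Phi$ with $\partial/\partial y_j$.
The restriction of this contraction to $L$ is bounded by a constant times
$|v_j\bmod Y_n|\,P_n$. The norm of an $(s,s)$-form at a point is comparable
to the mean modulus of its restrictions to complex $s$-planes. This gives
the first inequality. In the same way,
$\partial^2G_2/\partial y_j\partial\overline y_j$ is the value of $R'$ on a
positive form, obtained by contracting
$\delta_n^{-s}\Gamma^*\omega^{s+1}$, whose restriction to $L$ is a constant
times $|v_j\bmod Y_n|^2P_n$. Since $R'\gtrsim\omega^p$ on $\supp(R)$, the
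second inequality follows.

The function $G_2$ is psh and uniformly bounded on $\B$. So for $r\leq1/2$
the mean of $\Delta G_2$ on $\{|y|<r\}$ is $\lesssim r^{-2}$. By Lemmas
\ref{lemma_unique} and \ref{lemma_weak}, Corollary \ref{cor_normal}
applies, and gives $A_1\lesssim e^{\lambda n}+e^{-cn}A_2^{1/2}$. Taking
means on $\{|y|<r\}$ in (\ref{eq_gradient}), we get
$$\frac{\d}{\d r}\la\Pi_r\Lambda^iR,\Phi_n\ra\lesssim
e^{\lambda n}+r^{-1}e^{-cn}.$$
Integrate this between $(eC)^{-n}$ and $\delta:=e^{-2\lambda n}$, and use
Lemma \ref{lemma_convex} for smaller $r$. We obtain
$\la\Pi_\delta\Lambda^iR-\Lambda^iR,\Phi_n\ra\lesssim e^{-cn}$, with
constants depending on $\lambda$ but not on $i$. So the same bound holds
with $\tau$ in place of $\Lambda^iR$.

Put $\epsilon_n:=M_n-\la\tau,\Phi\ra\geq0$. By (\ref{eq_concave}) for
$S=\tau$ and $r=\delta$, we have for $n$ large
$$\epsilon_n\leq2C_1\lambda n(\epsilon_n-\epsilon_{n+l})+O(e^{-cn}).$$
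Hence
$\epsilon_{n+l}\leq(1-\frac1{2C_1\lambda n})\epsilon_n+O(e^{-cn})$, and
$\epsilon_n=O(n^{-1/(2C_1l\lambda)})$. Since $C_1$ and $l$ do not depend on
$\lambda$, we get $\Delta_n\leq\epsilon_n=O(n^{-\infty})$. The lemma now
follows from (\ref{eq_oscillation}).
\end{proof}

Apply this lemma to the form $hT_j^s$, where $j$ is the integer part of a
large multiple of $\log n$. With (\ref{eq_approx}), we obtain
\begin{equation}\label{eq_observable}
|\la\mu,h\circ f^n\ra-\la\nu,h\ra|\leq O(n^{-\infty})\|h\|_{\Cc^2}.
\end{equation}

\begin{lemma}\label{lemma_upper}
We have $\la\mu,\psi_n^s\ra\leq n\gamma_s+O(1)$.
\end{lemma}
\begin{proof}
Multiply the measure $(T^s\wedge[L])\,\d L$ by the density of $\mu$ with
respect to $T^s\wedge\omega^p$, which is bounded. We get a probability
measure $\widetilde\mu$ on the couples $(x,L)$ with $x\in L$, that is, on
the bundle of tangent $s$-planes. It projects to $\mu$. Use the standard
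pair of $L$ and put $x_n:=f^n(x)$ and $J_n:=\la\widetilde\mu,J(z_n)\ra$.

The measure $\widetilde\mu$ is bounded by a constant times the product of
$T^s\wedge\omega^p$ and the invariant measure on the fibers. Indeed, the
corresponding inequality for $(T_N^s\wedge[L])\,\d L$ holds pointwise with
a constant independent of $N$. If $e$ is a unit $s$-vector tangent to $L$,
then $\sum_{j<n}J(z_j)\geq2\log|\wedge^sDf^n(e)|$ by (\ref{eq_riccati}).
Moreover,
$$0\leq\psi_n^s(x)-\log|\wedge^sDf^n(e)|\leq-\log|\la e,e_{x,n}\ra|,$$
where $e_{x,n}$ is a most expanded decomposable unit $s$-vector. The mean
of the last term on a fiber is a finite universal constant. Hence
$$2\la\mu,\psi_n^s\ra\leq J_0+\cdots+J_{n-1}+O(1).$$
By Proposition \ref{prop_deviation} for $\pm J$ and Lemma
\ref{lemma_exponent}, the Ces\`aro means of $J_n$ tend to $2\gamma_s$. So
it is enough to show that
\begin{equation}\label{eq_cauchy}
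|J_{n'}-J_n|\lesssim n^{-2}\quad\mbox{for } n'\geq n.
\end{equation}
To do so, we approximate $J(z_n)$ by a smooth function of an earlier point
$x_i$.

Put $\beta:=e^{-C_0}/2$ and $\epsilon:=\beta/12$. For $i\geq0$ and
$a\geq1$, write $A:=Df^a(x_i)$. We claim that outside a set of
$\widetilde\mu$-measure $\lesssim e^{-ca}$, uniformly in $i$,
\begin{equation}\label{eq_good}
\Omega_{i+a}\geq e^{\beta a}\Omega_i,\qquad q_{i+a}\geq e^{-\epsilon a},
\qquad\|\wedge^{s+1}A\|^2\leq e^{2\epsilon a}\Omega_{i+a}^s/\Omega_i^s.
\end{equation}
By Jensen's inequality, $\la\widehat\mu,q\ra\geq2\beta$ on $\widehat\Mc$.
So by Proposition \ref{prop_deviation}, the mean of $q_j$ on a given
interval of time is larger than $\beta$, outside a set whose measure is
exponentially small in the length of the interval. With (\ref{eq_growth}),
this gives the first inequality. If the second one fails, then by
(\ref{eq_growth}) we have $q_j\leq e^{-\epsilon a/2}$ on an interval
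starting at $i+a$, of length proportional to $a$. So the same argument
applies. The third inequality is (\ref{eq_wedge}).

Assume (\ref{eq_good}). Then
$\alpha_{i+a}\geq e^{(\beta-\epsilon)a}\alpha_i$. So $A$ expands all the
vectors of $Y_i$ by at least $e^{(\beta-\epsilon)a/2}$, and $AA^*$ has $s$
eigenvalues $\geq e^{(\beta-\epsilon)a}$. The other ones are at most
$$\frac{\|\wedge^{s+1}A\|^2}{\|\wedge^sA\|^2}\leq
e^{2\epsilon a}\,\frac{\Omega_{i+a}^s}{\Omega_i^s}\,
\frac{\alpha_i^s}{\alpha_{i+a}^s}\leq e^{3\epsilon a}.$$
It follows that $Y_{i+a}=A(Y_i)$ makes an angle $\lesssim e^{-\beta a/4}$
with the sum of the eigenspaces of the $s$ large eigenvalues. If
${\rm pr}$ is the orthogonal projection onto $Y_{i+a}$, we deduce that
$$\|H^{(a)}(x_i)-{\rm pr}\|\lesssim e^{-\beta a/4},\quad\mbox{where}\quad
H^{(a)}(x_i):=AA^*(AA^*+e^{\beta a/2})^{-1}.$$

Let $b$ be the integer part of $\epsilon'a$, with $\epsilon'>0$ small, and
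let $n=i+a+b$. The $\widehat f$-orbit of $(x_{i+a},{\rm pr})$ is described
by (\ref{eq_riccati}) with the forms
$\Omega_j':=\alpha_{i+a}+\cdots+\alpha_j$ in place of $\Omega_j$. Outside a
set of measure $\lesssim e^{-cb}$, the first inequality in (\ref{eq_good})
gives $0\leq\Omega_j-\Omega_j'\leq\Omega_{i+a}\leq e^{-\beta b}\Omega_j$
for $j\geq n$. So for $b$ large
$$J(z_n)=J\circ\widehat f^b(x_{i+a},{\rm pr})+O(e^{-\beta b}).$$
The function $J\circ\widehat f^b$ has $\Cc^2$-norm at most $C^b$. Define
$$h_a(x):=J\circ\widehat f^b\big(f^a(x),H^{(a)}(x)\big).$$
Then $|h_a|\leq\|J\|_\infty$ and $\|h_a\|_{\Cc^2}\leq C^a$. If $\epsilon'$
is small enough, we have shown that $|J(z_n)-h_a(x_i)|\lesssim e^{-ca}$
outside a set of measure $\lesssim e^{-ca}$. By (\ref{eq_observable}),
$$|J_n-\la\nu,h_a\ra|\lesssim e^{-ca}+C^aO(n^{-\infty})
\quad\mbox{for } n\geq4a.$$
Using this for $n$ and $n'$, with the same integer $a$ close to
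$\frac2c\log n$, we get (\ref{eq_cauchy}).
\end{proof}

If $\lambda_{s+1}\neq-\infty$, Lemmas \ref{lemma_weak} and
\ref{lemma_upper} show that $n(\gamma_s-\gamma_{s+1})\to+\infty$. So
$\lambda_{s+1}<0$ in all cases, and Theorem \ref{th_irreducible} is proved.

\section{Attracting currents}\label{section_current}

We return to an arbitrary trapping region $U$. Let $m(r)$ be the number of
forms given by Proposition \ref{prop_spectrum} for $Q_r$, and let $K_i$ be
their supports. For $t\leq r$, $Q_t$ sends $\Cc(K_i)$ into $\Cc(K_{i^+})$.
So each $K_i$ carries at least one of the forms associated to $Q_t$. By the
second assertion of that proposition, the sets $\Cc(K_i)$ are disjoint.
Hence $m(t)\geq m(r)$.

We can therefore fix $0<r'<r\leq1/2$ such that $m(t)=m$ is constant on
$[r',r]$. The notations $E_i$, $K_i$, $V_i$, $n_0$ refer to this $r$. For
$t\in[r',r]$, the forms associated to $Q_t$ can be labelled
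$E_i^t\in\Cc(K_i)$, and $Q_tE_i^t=E^t_{i^+}$.

Lemma \ref{lemma_irreducible} allows us to apply Theorem
\ref{th_irreducible} to $f^{n_0}$ on $V_i$. We get a current
$\tau_i\in\Cc(V_i)$ and a measure $\nu_i=T^s\wedge\tau_i$ which is ergodic
and hyperbolic for $f^{n_0}$. By uniqueness, $\Lambda\tau_i=\tau_{i^+}$.
For $i\neq j$, the current $T^s$ vanishes on $V_i\cap V_j$, since otherwise
(\ref{eq_closed}) would produce an element of $\Cc(K_i\cap K_j)$. So the
$\nu_i$ have disjoint supports and the $\tau_i$ are linearly independent.

We have to show that there is no other invariant current in $U$. The main
point is the following lemma.

\begin{lemma}\label{lemma_weights}
Let $S\in\Cc(\overline U)$ and write $Q_t^\infty S=\sum c_i(t)E_i^t$ as a
convex combination. Then $c_i(r')=c_i(r)$ for every $i$.
\end{lemma}
\begin{proof}
Since the $\nu_i$ are distinct, there is a smooth function $v_0$ with
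$\ddc v_0\geq-\omega$ such that $v:=v_0-g\geq1$ and the numbers
$b_i:=\la\nu_i,v\ra$ are distinct. Put
$u_j:=\frac1j\sum_{a<j}v\circ f^{an_0}$. By (\ref{eq_birkhoff}), $u_j$
converges to $b_i$ in measure with respect to $T^s\wedge E_i^t$. Let $F$ be
a smooth function on $\mathbb R$. We claim that, uniformly in $j$ and $l$,
\begin{equation}\label{eq_flux}
\big|\la T^s\wedge(Q_r^lS-Q_{r'}^lS),F(u_j)\ra\big|^2\lesssim
\int_{r'}^r\la T^s\wedge Q_t^lS,F'(u_j)^2\ra\,\d t.
\end{equation}
Assume this and choose $F$ with $F'(b_i)=0$ for all $i$. Let $l\to\infty$
along multiples of $n_0$, and then let $j\to\infty$. By dominated
convergence, $\sum(c_i(r)-c_i(r'))F(b_i)=0$. The values $F(b_i)$ are
arbitrary, so the lemma follows.

We prove (\ref{eq_flux}). For $N$ large, replace $g\circ f^{an_0}$ by
$g_{N-an_0}\circ f^{an_0}$ in the definition of $u_j$. We get a smooth
function $u$ which tends uniformly to $u_j$ as $N\to\infty$. We have
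$0\leq u\leq C$ and, by (\ref{eq_green}), $\ddc u\geq-d^{jn_0}T_N$. So
$$\Phi:=u^2T_N^s+2Cd^{jn_0-N}\Psi_N$$
satisfies $\ddc\Phi\geq2\d u\wedge\dc u\wedge T_N^s$ on $\overline U$. For
$N$ large, its values on $\Cc(\overline U)$ are bounded by $C^2+1$. Let
$\Gamma$ be as in (\ref{eq_disc}) and
$S_\theta:=d^{-sl}\Gamma(\theta,\cdot)_*S$. Define
$$G_0(\theta):=\la S_\theta,F(u)T_N^s\ra,\quad
G_1(\theta):=\la S_\theta,F'(u)^2T_N^s\ra,\quad
G_2(\theta):=\la S_\theta,\Phi\ra.$$
The current $S\wedge\Gamma^*T_N^s$ is positive of bidimension $(1,1)$.
Apply to it the Cauchy-Schwarz inequality for the forms
$F'(u\circ\Gamma)\d\theta$ and $\partial(u\circ\Gamma)$. By
(\ref{eq_slice}), we obtain $|\nabla G_0|^2\lesssim G_1\Delta G_2$. The
function $G_2$ is subharmonic and uniformly bounded on the unit disc, so
$\int_{|\theta|\leq r}\Delta G_2\lesssim1$. Hence the means of $G_0$ on the
circles of radii $r$ and $r'$ differ by at most a constant times
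$(\int_{r'\leq|\theta|\leq r}G_1)^{1/2}$. Averaging in $y_1,\ldots,y_l$ and
letting $N\to\infty$ gives (\ref{eq_flux}).
\end{proof}

\begin{proposition}\label{prop_invariant}
Every invariant current $S\in\Cc(\overline U)$ is a convex combination of
the $\tau_i$.
\end{proposition}
\begin{proof}
Put $S':=\sum c_i(r)\tau_i$. Let $\Phi$ be psh, let $n$ be a multiple of
$n_0$, and put $G(t):=\la Q_t^nS,\Phi_n\ra$. By Proposition
\ref{prop_spectrum}, Theorem \ref{th_irreducible} and Lemma
\ref{lemma_weights}, both $G(r)$ and $G(r')$ are equal to
$\la S',\Phi\ra+O(n^{-2})$. By Lemma \ref{lemma_convex}, for $0<\delta<r'$
$$0\leq G(r')-G(0)\lesssim n^{-2}\log(1/\delta)+\delta C^n.$$
The right hand side is $O(1/n)$ for $\delta=(eC)^{-n}$. As
$G(0)=\la S,\Phi\ra$, we get $\la S,\Phi\ra=\la S',\Phi\ra$. Hence $S=S'$.
\end{proof}

The next proposition is the last assertion of Theorem \ref{th_current}.

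\begin{proposition}\label{prop_degree}
We have $a_n\lesssim e^{-cn}$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop_invariant}, $\Mc$ is the convex hull of the
averages of the $\nu_i$ along the cycles of $i\mapsto i^+$. These averages
are ergodic for $f$ and satisfy $\lambda_s>0>\lambda_{s+1}$. So Corollary
\ref{cor_normal} holds with some $\lambda<0$. We apply it to the trapping
region $U':=f^{-1}(U)$ and to the standard pairs. Put
$A_a:=\int\d L\int_{L\cap U'}\Nc_n^a\d P_n$. Stokes' formula, with a
cut-off function supported in $f^{-2}(U)$, gives
$$A_2\lesssim d^{-sn}\int_{U'}\|\wedge^{s+1}Df^n\|^2\omega^k\lesssim
\|\ddc\Psi_n\|_{U'}\lesssim\|\Psi_n\|_{L^1}\lesssim1.$$
Hence $A_1\lesssim e^{-cn}$ by (\ref{eq_normal}). As in the proof of
(\ref{eq_gradient}), if we contract $\d\Psi_n$ with a unit vector and
restrict the result to $L$, we get a form bounded by a constant times
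$\Nc_nP_n$. These restrictions, for all $L$ and all vectors, control the
norm of $\d\Psi_n$. So $\|\d\Psi_n\|_{U'}\lesssim A_1$. Using Stokes'
formula once more, we obtain
$a_n\lesssim\|\d\Psi_n\|_{U'}\lesssim e^{-cn}$.
\end{proof}

Let $\|\cdot\|_{-2}$ be the norm on currents which is dual to the
$\Cc^2$-norm. The following statement contains the convergence in Theorem
\ref{th_current}.

\begin{theorem}\label{th_nonclosed}
Let $S\in\Cc(\overline U)$ and let $\varphi$ be a real function of class
$\Cc^1$. There is a linear combination $\tau_{\varphi S}$ of the $\tau_i$
such that
$$\|\Lambda^n(\varphi S)-\Lambda^n\tau_{\varphi S}\|_{-2}\leq
Ce^{-cn}\|\varphi\|_{\Cc^1},$$
where $C,c>0$ are independent of $S$ and $\varphi$.
\end{theorem}
\begin{proof}
We can assume that $\varphi\geq0$ and $\|\varphi\|_{\Cc^1}\leq1$. Write
$Q=Q_r$. Let $n$ be a positive multiple of $n_0$, let $n'\geq Kn$ with $K$
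a large constant, and put $S_0:=\Lambda^{n'}(\varphi S)$. We have
$$\Lambda^nQ^nS_0-\Lambda^{2n}S_0=
\sum_{j=0}^{n-1}\Lambda^{2n-j-1}(\Pi_r-{\rm id})\Lambda Q^jS_0.$$
The currents $\Lambda Q^jS_0$ are positive, of mass $\leq1$, with support
in $f(\overline U)$. By (\ref{eq_closed}), their differentials have mass
$\lesssim d^{-n'/2}$. By Lemma \ref{lemma_log} and Proposition
\ref{prop_degree}, the sum has norm $\lesssim e^{-cn}$ if $K$ is large.
With Proposition \ref{prop_spectrum} we get
$$\|\Lambda^{2n}S_0-\Lambda^nQ^\infty S_0\|_{-2}\lesssim e^{-cn}.$$
The same computation applies to the closed form $S_0=E_i$ and gives
$\|\Lambda^{2n}E_i-\Lambda^nE_i\|_{-2}\lesssim e^{-cn}$. Summing this for
$n,2n,4n,\ldots$, we obtain $\|\Lambda^nE_i-\tau_i\|_{-2}\lesssim e^{-cn}$.

Every large integer $N$ can be written as $n'+2n$ with $n$ comparable to
$N$. Therefore $\Lambda^N(\varphi S)=\Lambda^Nt_N+O(e^{-cN})$ for some
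$t_N$ in the span of the $\tau_i$. The operator $\Lambda$ is bounded for
$\|\cdot\|_{-2}$ and has finite order on this span. Hence
$t_{N+1}-t_N=O(e^{-cN})$, and we take $\tau_{\varphi S}:=\lim t_N$.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{th_current}.}
For $\varphi=1$, the current $S_\infty:=\tau_S=\sum c_i\tau_i$ is the limit
of $\Lambda^{nn_0}S$, so it is positive of mass 1. Then $\sum c_i\nu_i$ is
a probability measure. Since the $\nu_i$ have disjoint supports, the
combination is convex. \hfill$\square$

\section{Equilibrium measures}\label{section_measure}

We now prove Theorem \ref{th_measure}. By Theorem \ref{th_current}, the
$\tau_i$ are the extremal points of the set of $\Lambda$-periodic currents
in $\Cc(U)$, so they do not change when $f$ is replaced by an iterate. We
assume that they are invariant. Then $\Mc$ is the convex hull of the
$\nu_i$. The hyperbolicity and the disjointness of the supports were
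obtained in the last section.

\medskip\noindent
{\bf Exponential mixing.} Let $\varphi,\psi$ be real functions of
$\Cc^2$-norm $\leq1$. The current $\tau_{\varphi\tau_i}$ lies between
$-\tau_i$ and $\tau_i$. Intersecting with $T^s$, we see that it is a
multiple of $\tau_i$. Testing on $\omega^s$ shows that the factor is
$\la\nu_i,\varphi\ra$. We have
$\pm\ddc(\varphi(\psi\circ f^n))\lesssim\omega+\omega_n$. So
(\ref{eq_approx}) and Theorem \ref{th_nonclosed} give
\begin{align*}
\la\nu_i,\varphi(\psi\circ f^n)\ra
&=\la\tau_i,\varphi(\psi\circ f^n)T_{n+l}^s\ra+O(d^{-l})\\
&=\la\Lambda^n(\varphi\tau_i),\psi T_l^s\ra+O(d^{-l})\\
&=\la\nu_i,\varphi\ra\la\nu_i,\psi\ra+O(C^le^{-cn}+d^{-l}).
\end{align*}
It is enough to take for $l$ the integer part of a small multiple of $n$.
\hfill$\square$

\medskip

For the entropy we need a volume estimate. It refines the one in
\cite[Section 2]{Dinh}, which follows de Th\'elin \cite{deThelin}.

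\begin{lemma}\label{lemma_volume}
Let $h$ be a continuous function and $b>\max_i\la\nu_i,h\ra$. Let $W_n$ be
the set of points in $U$ where $\sum_{j<n}h\circ f^j>nb$. Then
$$\int_{W_n}\omega_{n_1}\wedge\ldots\wedge\omega_{n_k}\lesssim
e^{-cn}d^{sn}\quad\mbox{for } n>n_1\geq\cdots\geq n_k\geq0.$$
\end{lemma}
\begin{proof}
Masses are taken on compact subsets of the basin, which are enlarged at
each use of Stokes' formula. Proposition \ref{prop_degree} holds on these
sets, since it applies to every trapping region $f^{-j}(U)$. We first
observe that
\begin{equation}\label{eq_higher}
\|\omega_n^j\|\lesssim e^{-cn}d^{sn}\ \mbox{ for } j>s
\qquad\mbox{and}\qquad\|T^s\wedge\omega_n\|\lesssim e^{-cn}.
\end{equation}
Indeed, for $j>s+1$ the identity $\omega^j=\ddc(\Psi\wedge\omega^{j-s-1})$
gives $\|\omega_n^j\|\lesssim\|\omega_n^{j-1}\|$. For the second estimate,
as in (\ref{eq_approx}) we have
$$\|T^s\wedge\omega_n\|\lesssim\|T_{n+l}^s\wedge\omega_n\|+d^{-l}\lesssim
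C^le^{-cn}+d^{-l},$$
and we take $l$ close to a small multiple of $n$.

If $\Theta$ is a product of factors $T$ and $\omega_j$, then
(\ref{eq_green}) and Stokes' formula give
$$\|\Theta\wedge\omega_a\|\lesssim d^a\|\Theta\wedge T\|+\|\Theta\|.$$
We call this {\it expanding} the factor $\omega_a$. Terms with more than
$s$ factors $T$ vanish.

Fix small numbers $0<\epsilon_0\ll\epsilon_1\ll\cdots\ll\epsilon_{k+1}$.
One of the $k+1$ intervals $[(1-\epsilon_{a+1})n,(1-\epsilon_a)n)$ contains
no $n_i$. Write $\epsilon:=\epsilon_a$, $\epsilon':=\epsilon_{a+1}$ and
$n':=\lceil(1-\epsilon)n\rceil$. Let $j$ be the number of indices with
$n_i\geq n'$. Our integral is at most $e^{C\epsilon n}I$, where
$$I:=\int_{W_n}\omega_{n'}^j\wedge\omega_{n_{j+1}}\wedge\ldots\wedge
\omega_{n_k}\qquad\mbox{and}\qquad n_i\leq(1-\epsilon')n\ \mbox{ for } i>j.$$
It is enough to show that $I\lesssim e^{-c\epsilon'n}d^{sn}$ with $c$
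independent of the $\epsilon_a$.

When we expand a factor $\omega_{n_i}$ with $i>j$, the term containing
$d^{n_i}T$ is $\lesssim d^{(s-\epsilon')n}$, as we see by expanding all the
other factors. So up to such errors we may delete any factor of index
$i>j$. If $j\neq s$, we delete all of them. We are left with
$\|\omega_{n'}^j\|$, which is at most $d^{(s-1)n}$ if $j<s$ and is
controlled by (\ref{eq_higher}) if $j>s$.

If $j=s$ and $n_{s+1}\geq\epsilon'n$, we keep only
$\omega_{n'}^s\wedge\omega_{n_{s+1}}$ and expand its first $s$ factors. We
get the terms $d^{in'}\|T^i\wedge\omega_{n_{s+1}}\|$ with $i\leq s$. They
are at most $d^{(s-\epsilon')n}$ for $i<s$, and
$\lesssim e^{-c\epsilon'n}d^{sn}$ for $i=s$ by (\ref{eq_higher}).

If $j=s$ and $n_{s+1}<\epsilon'n$, then using the standard pairs we have
$$I\leq e^{C\epsilon'n}\int_{W_n}\omega_{n'}^s\wedge\omega^p\leq
e^{C\epsilon'n}d^{sn}\int P_{n'}(W_n\cap L)\,\d L.$$
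Fix $b'$ strictly between $\max_i\la\nu_i,h\ra$ and $b$. If the
$\epsilon_a$ are small, then $\sum_{i<n'}h\circ f^i\geq n'b'$ on $W_n$. By
Proposition \ref{prop_deviation}, the last integral is $\lesssim e^{-cn}$
with $c$ independent of the $\epsilon_a$. This completes the proof.
\end{proof}

\noindent
{\bf Measures of maximal entropy.} Let $\mu$ be an ergodic measure on $\Ac$
different from the $\nu_i$. Then $\mu\notin\Mc$. So there are $h$ and $b$
as in Lemma \ref{lemma_volume}, and a number $b''$, with
$\la\mu,h\ra>b''>b$. The set of points of $\Ac$ where
$\sum_{j<n}h\circ f^j>nb''$ has $\mu$-measure tending to 1. Let
${\rm h}(\mu)$ be the entropy of $\mu$ and let $\eta>0$. By the Brin-Katok
theorem \cite{BrinKatok}, for $\delta$ small and $n$ large this set
contains an $(n,\delta)$-separated family of at least
$e^{n({\rm h}(\mu)-\eta)}$ points.

For $\delta$ small, the Bowen balls of radius $\delta/2$ centered at these
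points are disjoint and contained in $W_n$. By Lelong's inequality, each of
them has volume at least $c(\delta)>0$ for the form $\sum_{j<n}\omega_j$.
This is Gromov's argument \cite{Gromov}, see \cite[Section 2]{Dinh}. Lemma
\ref{lemma_volume} then gives
$$c(\delta)e^{n({\rm h}(\mu)-\eta)}\leq
\int_{W_n}\Big(\sum_{j<n}\omega_j\Big)^k\lesssim n^ke^{-cn}d^{sn}.$$
Hence ${\rm h}(\mu)<s\log d$.

On the other hand, every attracting set of dimension $s$ has topological
entropy $s\log d$ and carries an ergodic measure with this entropy
\cite[Theorem 1.2 and Corollary 1.5]{Taflin2}. For the attracting set of
$V_i$, this measure can only be $\nu_i$. Theorem \ref{th_measure} is
proved. \hfill$\square$

\medskip\noindent
{\bf Proof of Corollary \ref{cor_dinh}.} Under (D), $U$ carries $[L]$ and
does not meet $\supp(T^{s+1})$ \cite[Section 1]{Dinh}, so its dimension is
$s$. By \cite[Theorem 1.1]{Dinh}, $\Lambda^nE_i\to\tau$ for every $i$.
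Hence $m=1$ and $\tau_1=\tau$. We apply Theorems \ref{th_current} and
\ref{th_measure}. \hfill$\square$

\section{Remarks and questions}\label{section_remark}

The speed in Theorem \ref{th_current} cannot be improved, even under (D),
and $c$ can be arbitrarily small. Take $0<|\epsilon|<1$ and
$$f[z_0:z_1:z_2]=[z_0^2:z_1^2:z_2^2+\epsilon z_0z_2].$$
For $0<\eta<1-|\epsilon|$, the set $\{|z_2|<\eta\max(|z_0|,|z_1|)\}$ is a
trapping region satisfying (D), with $\tau=[z_2=0]$. The operator $\Lambda$
sends $[z_2=az_0]$ to $[z_2=(a^2+\epsilon a)z_0]$. For small $a\neq0$, the
distance from the $n$-th image to $\tau$ is of order $|\epsilon|^n$.

Several currents are needed in general. As noted in \cite{Dinh}, the union
of the three coordinate lines is an attracting set of
$[z_0^d:z_1^d:z_2^d]$ with three attracting currents. Composing this map
with a permutation of the coordinates shows that $\Lambda$ can permute the
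$\tau_i$ non-trivially.

\medskip\noindent
{\bf Questions.} Some of the problems raised in \cite{Dinh,Taflin2} are not
addressed here.

{\bf 1.} Is $T^s$ laminar in the basin of $\Ac$? Are the saddle periodic
points in $\Ac$ equidistributed with respect to $\sum\nu_i$? See
\cite{Daurat2} for results in $\P^2$.

{\bf 2.} Our theorems apply to small trapping regions around a decreasing
intersection of attracting sets. Is such an intersection always an
attracting set?

\end{document}
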